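\documentclass[a4paper,10pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate,algorithm,algpseudocode}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cl}[thm]{Claim}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cost}{\mathrm{cost}}

\title{Unsplittable flow on trees via flat orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\bfseries Abstract:}
An instance of \emph{unsplittable flow on trees} consists of a tree with edge capacities and $n$ tasks, each having a path, a demand and a weight. One seeks a maximum-weight set of tasks that respects the capacities. Chekuri, Ene and Korula obtained the approximation ratios $O(\log n)$ for unit weights and $O(\log^2 n)$ for arbitrary weights in 2009, and in both cases the existence of a constant-factor approximation has been open.

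$\quad$We answer both questions. For unit weights, we give a constant-factor approximation algorithm. For arbitrary weights, we prove that every constant factor is NP-hard to achieve, and we give an $O(\log\log n)$-approximation algorithm. The algorithms are deterministic. They round a new linear program along flat orders, the tool used by Madarasi for distance matchings. The results extend to bag constraints, where the hardness holds even on a path.
\end{quote}

\section{Introduction}\label{sec:intro}
The input of the \emph{unsplittable flow problem on trees} (UFT) is a tree $T=(V,E)$ with capacities $u_e>0$ and a set $N$ of $n$ tasks. Task $i$ has a path $P_i$ in $T$, a demand $d_i>0$ and a weight $w_i>0$. A set of tasks is \emph{feasible} if, for every edge $e$, the total demand of its members using $e$ is at most $u_e$. We look for a feasible set of maximum weight.

The difficulty comes from tasks that almost fill an edge. For example, let $T$ be a path whose $i$th edge has capacity $2^{n-i}$, and let task $i$ use the first $i$ edges with demand $2^{n-i}$. No two tasks fit together, although one half of every task fits simultaneously. Hence the natural linear program has integrality gap $\Omega(n)$~\cite{CCGK}.

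The problem models the admission of bandwidth requests in a tree network. If $T$ is a path, then it can also be read as a time line along which the supply of a resource varies. A job with several possible execution times then gives rise to several tasks. This leads to the variant with \emph{bag constraints}, in which $N$ is partitioned into bags and at most one task may be chosen from each bag.

\paragraph{Previous work}
UFT is APX-hard already for unit demands and unit weights~\cite{GVY}. For unit demands and arbitrary weights, Chekuri, Mydlarz and Shepherd~\cite{CMS} bounded the integrality gap by $4$, and Harb~\cite{Harb} recently improved this to $5/2$. A $48$-approximation is known if the largest demand is at most the smallest capacity~\cite{CMS}. On paths, no such assumption is needed: a constant-factor approximation~\cite{BSW} was followed by a PTAS~\cite{GMW}.

For general trees, Chekuri, Ene and Korula~\cite{CEK} gave an $O(\log n)$-approximation for unit weights and an $O(\log^2 n)$-approximation for arbitrary weights. Friggstad and Gao~\cite{FG} matched the latter by linear programming. Adamaszek, Chalermsook, Ene and Wiese~\cite{ACEW} extended it to submodular objectives and refined it in terms of the pathwidth. Parameterized algorithms are given in~\cite{MW}. To our knowledge, neither ratio of~\cite{CEK} has been improved in polynomial time, and no hardness beyond APX-hardness was known. Whether a constant ratio is possible is the main question left open by this line of work.

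For bag constraints on a path, Grandoni, Ingala and Uniyal~\cite{GIU} obtained the ratios $O(1)$ for unit weights and $O(\log n/\log\log n)$ for arbitrary weights; see also the recent account in~\cite{AGTW}.

Our starting point is the work of Madarasi~\cite{Mad} on the $d$-distance matching problem. There, the variables of a fractional solution are arranged in a \emph{flat order}, in which every variable conflicts with only a small total value of later ones. The solution is then rounded along this order by the fractional local ratio method, which goes back to Bar-Yehuda et al.~\cite{BHNSS}. Two obstacles arise for UFT. Feasibility is not determined by pairs of tasks, and even the graph of infeasible pairs may contain large induced complete bipartite graphs.

\paragraph{Our results}
Let $\rho=\min\{n,w_{\max}/w_{\min}\}$. We give a deterministic polynomial-time $O(\log\log 4\rho)$-approximation algorithm for UFT (Theorem~\ref{thm:main}). The ratio is thus $O(\log\log n)$ in general and constant for unit weights (Corollary~\ref{cor:unw}). The first obstacle is removed by a linear program that itself selects the pairs to be treated as conflicting. The second is removed by splitting the tasks into $O(\log\log 4\rho)$ classes, inside which an $O(1)$-flat order exists on a constant fraction of the total LP value.

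A separate argument shows that some dependence on the weights is necessary: weighted UFT has no constant-factor approximation unless P${}={}$NP (Theorem~\ref{thm:hard}). With bag constraints, the same approximation ratio holds, and the hardness holds on paths (Theorem~\ref{thm:bag}).

\paragraph{Notation}
Every path has at least one edge, and every single task is assumed to be feasible. For $I\subseteq N$, let $I_e$ be the set of tasks in $I$ whose path contains the edge $e$. We write $f(X)=\sum_{a\in X}f_a$ and $wx=\sum_i w_ix_i$. The optimum value is denoted by $\OPT$, and $\log$ is the binary logarithm. We make no attempt to optimize constants.

\section{Complexity}\label{sec:complexity}
We pass through an intermediate problem, called the \emph{last-edge problem}. Its input is a rooted tree and a set of weighted tasks, each of which is a path directed away from the root. The tasks are partitioned into bags, and the tasks of a bag have the same first vertex and the same length. A set of tasks is \emph{admissible} if it has at most one task from each bag and none of its tasks contains the last edge of another. The objective is to maximize the weight of an admissible set.

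\begin{lem}\label{lem:lastedge}
For every constant $C$, it is NP-hard to approximate the last-edge problem within a factor of $C$.
\end{lem}

The proof needs two claims. The first is a version of Feige's theorem on maximum coverage~\cite{Feige}. We include its derivation because we rely on the additional properties of the instances.

\begin{cl}\label{cl:cover}
For every $\eta\in(0,1)$, there are integers $q\geq2$ and $f$ with the following property. Suppose that we are given an integer $k$ and $qk$ nonempty subsets of a set $\Omega$, each of size at most $|\Omega|/k$, such that every element lies in at most $f$ of them. It is NP-hard to distinguish between the following cases.
\begin{itemize}
\item \textsc{Yes}: some $k$ of the sets cover $\Omega$.
\item \textsc{No}: for every $\lambda\geq0$, any $\lambda k$ of the sets cover at most $(1-e^{-\lambda}+\eta)|\Omega|$ elements.
\end{itemize}
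\end{cl}
\begin{proof}
We use the hardness of label cover~\cite{ALMSS,Raz,Feige}. For every $\gamma>0$, there are alphabets $\Sigma,\Gamma$ with $|\Sigma|\geq2$ for which the following is NP-hard. Given a biregular bipartite graph $(A,B;F)$ and a map $\pi_e:\Sigma\to\Gamma$ for each $e\in F$, decide whether some labeling of $A$ by $\Sigma$ and of $B$ by $\Gamma$ satisfies all edges, or every labeling satisfies at most a $\gamma$ fraction of them. Here $e=ab$ is satisfied if $\pi_e$ maps the label of $a$ to the label of $b$.

Let $t$ be a large constant. The set $\Omega$ consists of the tuples $(b,e_1,\dots,e_t,\varphi)$, where $b\in B$, each $e_r=a_rb$ is an edge, and $\varphi:\Gamma\to\{1,\dots,t\}$. For every $(a,\alpha)\in A\times\Sigma$, take the set of tuples for which $a_r=a$ and $\varphi(\pi_{e_r}(\alpha))=r$ hold for some $r$. Put $k=|A|$, $q=|\Sigma|$ and $f=tq$. In a uniformly random tuple, each $e_r$ and each $a_r$ is uniformly distributed, so the sets have the stated properties. If a labeling satisfies all edges, then the $k$ sets given by the labels of $A$ cover $\Omega$.

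Suppose that no labeling satisfies more than a $\gamma$ fraction of the edges. A family of $\lambda k$ sets gives lists $L_a\subseteq\Sigma$ of average size $\lambda$. We may assume $\lambda\leq\lambda_0:=\ln(1/\eta)$, as otherwise there is nothing to prove. For any $\ell$, the probability that some $L_{a_r}$ has more than $\ell$ elements is at most $t\lambda_0/\ell$.

Fix $r\neq r'$, and let $p$ be the probability that $L_{a_r}$ and $L_{a_{r'}}$ have size at most $\ell$ and their images under $\pi_{e_r}$ and $\pi_{e_{r'}}$ intersect. Label every $a$ by a random element of its list. Independently, label every $b$ by the image of a random element of $L_a$ along a random edge $ab$. (If a list is empty, use any label.) In expectation, at least a $p/\ell^2$ fraction of the edges is satisfied, so $p\leq\ell^2\gamma$.

If the $t$ images are pairwise disjoint, then a random $\varphi$ leaves the tuple uncovered with probability at least $(1-1/t)^{\sum_r|L_{a_r}|}$. By Jensen's inequality, the uncovered fraction of $\Omega$ is at least
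\[
(1-1/t)^{t\lambda}-t\lambda_0/\ell-t^2\ell^2\gamma .
\]
Choosing $t$, $\ell$ and $\gamma$ in this order makes this at least $e^{-\lambda}-\eta$ for all $\lambda\leq\lambda_0$.
\end{proof}

The next step is a constant-depth variant of the group Steiner tree construction of Halperin and Krauthgamer~\cite{HK}. Fix an integer $H\geq2$ and take an instance of Claim~\ref{cl:cover} with $\eta=1/H^2$. Let $R$ be the complete $qk$-ary tree of depth $H$, with the children of each inner node indexed by the given sets.

Consider the following random process. The root is marked. Every marked inner node independently draws a uniform element of $\Omega$, and marks the children whose sets contain this element. An outcome $g$ of the process is called a \emph{group}, and $\Pr(g)$ is its probability. Only a constant number of nodes is marked, so there are polynomially many groups. Each leaf is marked with a probability in $(0,k^{-H}]$.

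Let $S$ be a set of nodes of $R$ that is closed under taking ancestors. Let $p(S)$ be the probability that $S$ contains a marked leaf of $R$, and let
\[
\cost(S)=\sum_{v\in S}k^{-\mathrm{depth}(v)}.
\]

\begin{cl}\label{cl:steiner}
In the \textsc{Yes} case, some such $S$ has exactly $k^\ell$ nodes at each depth $\ell$ and satisfies $p(S)=1$. In the \textsc{No} case, every such $S$ satisfies $p(S)\leq 9\,\cost(S)/H^2$.
\end{cl}
\begin{proof}
In the \textsc{Yes} case, take the nodes reached from the root using only the $k$ sets of a cover.

Consider the \textsc{No} case. Let $p_v$ be the probability that the process started at $v$ marks a leaf in $S$. Put $c_v=0$ for $v\notin S$, and $c_v=1+\frac1k\sum_{v'}c_{v'}$ for $v\in S$, where $v'$ runs over the children of $v$. At the root, these values are $p(S)$ and $\cost(S)$. We prove by induction that $c_v\geq h^2p_v/9$ if $v$ has height $h$. This is clear if $v\notin S$ or $h\leq1$.

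Let $v\in S$ have height $h+1\geq2$, and write $p=p_v$ and $m=\frac1k\sum_{v'}p_{v'}$. Imagine that all inner nodes draw their elements in advance. The processes started at the children then succeed independently of the element drawn by $v$. The process at $v$ succeeds exactly if this element lies in the set of a successful child. The \textsc{No} condition and Jensen's inequality give $p\leq1-e^{-m}+\eta$. Consequently $m\geq p+p^2/2-2\eta$: this is trivial for $p<\eta$, and otherwise follows from $-\ln(1-s)\geq s+s^2/2$ with $s=p-\eta$. Therefore
\[
c_v\geq1+\frac{h^2m}{9}\geq\frac{h^2p}{9}+\frac12+\frac{h^2p^2}{18}\geq\frac{h^2p}{9}+\frac{hp}{3}\geq\frac{(h+1)^2p}{9}.\qedhere
\]
\end{proof}

The last-edge problem has no costs. We simulate them recursively, by making a long task destroy the instances through which it passes. The shape of the recursion is inspired by the game graphs of Krawczyk and Walczak~\cite{KW}.

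\begin{proof}[Proof of Lemma~\ref{lem:lastedge}]
Let $Z=\sum_{\ell=0}^Hq^\ell$, and note that $Z\geq H^2$. We construct instances $G_0,\dots,G_Z$. Each of them has all its leaves at the same depth and comes with a distribution on its root-to-leaf paths, called its \emph{walk}. We maintain that, for every task $i$,
\begin{equation}\label{eq:inv}
w_i\leq q^H\Pr(\text{the walk uses the last edge of }i).
\end{equation}
The instance $G_0$ is a single edge with no tasks.

Given $G=G_r$ of depth $L$, put $K=q^HL$. The walk of $G'=G_{r+1}$ proceeds as follows. For $\ell=0,\dots,H$, it passes through $Kq^\ell$ copies of $G$ in series, making an independent walk in each. After these copies, if $\ell<H$, it takes one of $qk$ edges uniformly at random. These $H$ choices describe a leaf $b$ of $R$. Finally, it takes an edge indexed by a random group $g$, conditioned on $g$ marking $b$.

The tree of $G'$ is the tree of all histories of this walk, so different histories lead to different copies of $G$. Its leaves are the triples $(\omega,b,g)$, where $\omega$ lists the outcomes of the $KZ$ walks in copies of $G$. Note that $\omega$ is independent of $b$.

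Every copy of $G$ keeps its own tasks and bags. Its weights are multiplied by the probability of reaching its root and divided by $KZ$. In addition, for each leaf $(\omega,b,g)$ there is a \emph{new task}, which runs from the root of $G'$ to this leaf and has weight $\Pr(\omega)\Pr(g)$. The new tasks with the same pair $(\omega,g)$ form a bag.

The walk reaches $(\omega,b,g)$ with probability at least $\Pr(\omega)(qk)^{-H}k^H\Pr(g)$, so \eqref{eq:inv} is preserved. The depth of $G_Z$ depends only on $H$, and its degrees are polynomially bounded. Hence $G_Z$ can be constructed in polynomial time.

\medskip\noindent\emph{Case 1: a \textsc{Yes} instance.}
Let $S$ be as in Claim~\ref{cl:steiner}. The uniform choices made before a copy of $G$ describe a node of $R$. Leave the copy empty if this node is in $S$, and use an optimal solution of $G$ in it otherwise. The expected number of copies of the first kind on the walk is $\sum_\ell Kq^\ell q^{-\ell}=K(H+1)$. For every $(\omega,g)$, choose a new task $(\omega,b,g)$ with $b\in S$. This is possible since $p(S)=1$, and these tasks pass through empty copies only. With $\epsilon=(H+1)/Z$, we get $\OPT(G')\geq1+(1-\epsilon)\OPT(G)$. Hence
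\begin{equation}\label{eq:yes}
\OPT(G_Z)\geq\frac{1-(1-\epsilon)^Z}{\epsilon}\geq\frac{Z}{2(H+1)}.
\end{equation}

\noindent\emph{Case 2: a \textsc{No} instance.}
Fix an admissible set in $G'$, and call the last edges of its tasks \emph{closed}. For $t=1,\dots,KZ$, let $O_t$ be the indicator of the event that the walk meets no closed edge before entering its $t$th copy of $G$. Let $V_t$ be the weight of the tasks chosen in that copy, measured in the original weights of $G$. Put $a=\frac1{KZ}\sum_t\Ex O_t\in[0,1]$.

Chosen tasks have distinct last edges, and a walk in $G$ has $L$ edges. By~\eqref{eq:inv}, $V_t$ is therefore at most $q^HL=K$ times the probability that the walk meets a closed edge in the $t$th copy, conditioned on the history up to that copy. The first closed edge of the walk lies in at most one copy, so $\sum_t\Ex[O_tV_t]\leq K$. Thus the tasks chosen in the copies have total weight
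\[
\frac1{KZ}\sum_t\Ex V_t\leq(1-a)\OPT(G)+\frac1Z.
\]

For fixed $\omega$, let $S_\omega$ consist of the leaves $b$ occurring in chosen new tasks $(\omega,b,g)$, together with their ancestors in $R$. Because of the bags, these tasks have total weight at most $\Pr(\omega)p(S_\omega)$. Suppose that the walk has outcomes $\omega$ and that its $t$th copy belongs to a node of $S_\omega$. Then the walk follows a proper initial part of a chosen new task up to this copy, so $O_t=1$. A node of depth $\ell$ is visited with probability $(qk)^{-\ell}$ and accounts for $Kq^\ell$ copies, which gives $\Ex[\sum_tO_t\mid\omega]\geq K\cost(S_\omega)$. Hence $\Ex\,\cost(S_\omega)\leq Za$, and by Claim~\ref{cl:steiner} the chosen new tasks have total weight at most $9Za/H^2$.

Adding the two bounds, we obtain $\OPT(G')\leq\max\{\OPT(G),9Z/H^2\}+1/Z$. Therefore
\begin{equation}\label{eq:no}
\OPT(G_Z)\leq 9Z/H^2+1\leq10Z/H^2.
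\end{equation}
The bounds \eqref{eq:yes} and \eqref{eq:no} differ by a factor of at least $H/40$, and $H$ was arbitrary.
\end{proof}

\begin{thm}\label{thm:hard}
For every constant $C$, it is NP-hard to approximate UFT within a factor of $C$.
\end{thm}
\begin{proof}
Take an instance of the last-edge problem with $n\geq2$ tasks and depth $L$. An edge whose lower end has depth $\ell$ gets capacity $n^{L-\ell}$. The demand of a task is the capacity of its last edge. The tasks of a bag have a common first vertex and a common demand. Attach a pendant edge with this capacity to that vertex, and extend the tasks of the bag by this edge.

The pendant edges express exactly the bag constraints. A chosen task fills its last edge, so no other chosen task may use that edge. If an original edge $e$ is not the last edge of any chosen task, then every chosen task using $e$ has demand at most $u_e/n$, so its capacity is respected. Hence the feasible sets are exactly the admissible sets, and Lemma~\ref{lem:lastedge} applies.
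\end{proof}

\section{Weighted unsplittable flow on trees}\label{sec:weighted}
Section~\ref{sec:flat} collects the rounding tools, and Section~\ref{sec:lp} derives pairwise conflicts from a linear program. Section~\ref{sec:classes} splits the tasks into classes with few conflicts, and Section~\ref{sec:alg} assembles the algorithm.

We first delete the tasks of weight less than $w_{\max}/n$. Their total weight is less than that of the heaviest task, so the optimum drops by a factor of at most $2$. After scaling the smallest remaining weight to $2$, we have
\begin{equation}\label{eq:range}
2\leq w_i\leq2^D\quad\text{for all }i\in N,\qquad\text{where }D=\lceil\log\rho\rceil+1.
\end{equation}

\subsection{Flat orders}\label{sec:flat}
In this subsection, $A$ is a set of tasks, $x\in[0,1]^A$, and $G$ is a simple graph on $A$. The following definition and lemma are those of~\cite{Mad}, stated for an arbitrary conflict graph; see also~\cite{BHNSS}.

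\begin{defn}
An order of $A$ is \textbf{$\theta$-flat} for $G$ with respect to $x$ if, for every $i\in A$, the sum of $x$ over $i$ and its later neighbors is at most $\theta$.
\end{defn}

\begin{lem}\label{lem:lr}
Given a $\theta$-flat order, an independent set $I$ of $G$ with $\theta w(I)\geq wx$ can be found in polynomial time.
\end{lem}
\begin{proof}
We use induction on $|A|$ and allow arbitrary real weights. Delete the vertices of nonpositive weight; this does not decrease $wx$. If nothing remains, return $\emptyset$. Otherwise let $i$ be the first vertex, and obtain $w'$ by subtracting $w_i$ from the weights of $i$ and its neighbors. Then $w'_i=0$ and $wx\leq w'x+\theta w_i$. By induction, $G-i$ has an independent set $I'$ with $\theta w'(I')\geq w'x$. Add $i$ to $I'$ if this preserves independence. The resulting set $I$ contains $i$ or a neighbor of $i$, so $w(I)\geq w'(I')+w_i$.
\end{proof}

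We will combine graphs whose flat orders differ. To this end, define the \emph{overlap} of $G$ as
\[
\Phi(G)=\sum_{ij\in E(G)}x_ix_j\min\{w_i,w_j\}.
\]
The overlap of a union of graphs is at most the sum of their overlaps.

\begin{lem}\label{lem:overlap}
If $G$ has a $\theta$-flat order, then $\Phi(G)\leq\theta\, wx$. Conversely, if $\Phi(G)\leq\theta\,wx$ for some $\theta>0$, then an independent set of weight at least $wx/(4\theta+2)$ can be found in polynomial time.
\end{lem}
\begin{proof}
Given an order, let $\xi_i$ be the sum of $x$ over the later neighbors of $i$. Then $\Phi(G)\leq\sum_iw_ix_i\xi_i$, which proves the first statement. Equality holds for an order by nondecreasing weight. In this order, the vertices with $\xi_i>2\theta$ carry at most half of $wx$. After their deletion the order is $(2\theta+1)$-flat, and Lemma~\ref{lem:lr} applies.
\end{proof}

The next lemma controls the loads of the edges by a graph. It adapts the binning idea of~\cite{CMS}.

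\begin{lem}\label{lem:bins}
For every $B\geq1$, one can construct in polynomial time a graph on $A$ with a $4B$-flat order such that every independent set $I$ satisfies
\begin{equation}\label{eq:bins}
\sum_{j\in I_e:\,d_j\leq t}d_j\ \leq\ 4t+\frac2B\sum_{j\in A_e:\,d_j<2t}d_jx_j\qquad\text{for all }e\in E\text{ and }t>0.
\end{equation}
\end{lem}
\begin{proof}
Root the tree. The \emph{top} of a task is the vertex of its path closest to the root. It divides the path into at most two \emph{legs}. The mass of a leg is the $x$-value of its task. Let $A^r$ be the set of tasks with demand in $(2^{r-1},2^r]$. We treat each nonempty $A^r$ separately.

Going from the leaves upwards, we partition the legs through each edge into \emph{bins}. For the edge above a vertex $v$, start with the bins of the edges directly below $v$ and remove the legs with top $v$. Add a singleton bin for each leg with lower end $v$. Then merge two bins of mass less than $B$ as long as two such bins exist. All bins have mass less than $2B$, and an edge $e$ has at most $1+x(A^r_e)/B$ bins.

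Join two tasks if their legs share a bin on some edge, and order the tasks by nonincreasing depth of their tops. Two legs in a common bin stay together until one of them ends. Hence $i$ and all its later neighbors are represented in the bins that hold the legs of $i$ on their highest edges. There are at most two such bins, so the order is $4B$-flat.

An independent set has at most one task in each bin. If $A^r$ contains a demand of at most $t$, then $2^r<2t$. The left side of~\eqref{eq:bins} is therefore at most $\sum_{r:\,2^r<2t}2^r(1+x(A_e^r)/B)$, which is at most the right side.
\end{proof}

As a first application, we show that the room left by a task on an edge may be exceeded by a constant factor.

\begin{lem}\label{lem:repair}
Suppose that $I\subseteq N$ satisfies
\begin{equation}\label{eq:quasi}
d(I_e\setminus\{i\})\leq48(u_e-d_i)\qquad\text{for all }e\in E\text{ and }i\in I_e.
\end{equation}
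Then a feasible subset of $I$ of weight $\Omega(w(I))$ can be found in polynomial time.
\end{lem}
\begin{proof}
Rank the tasks by demand, breaking ties in a fixed way. For an edge $e$ with $I_e\neq\emptyset$, let $i_e$ be the highest-ranked task in $I_e$, and put $s_e=u_e-d_{i_e}$. Let $H_e$ consist of $i_e$ and the tasks in $I_e$ with demand greater than $s_e/8$. By~\eqref{eq:quasi}, $|H_e|\leq385$. Let $G_1$ be the union of the complete graphs on the sets $H_e$.

Let $U\subseteq I$ be nonempty, and consider the subtree spanned by the at most $2|U|$ endpoints of its paths. These endpoints and the branching vertices divide the subtree into at most $4|U|$ paths, and $U_e$ is constant along each of them. On one such path, the sets $H_e\cap U$ are nested, as each consists of some number of highest-ranked members of $U_e$. Hence $G_1[U]$ has at most $2\cdot385^2|U|$ edges, and it has a vertex of degree at most $4\cdot385^2$. Repeatedly removing a vertex of minimum degree thus gives an $O(1)$-flat order for $G_1$ with respect to $x\equiv1$.

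Let $G_2$ be the graph of Lemma~\ref{lem:bins} for $A=I$, $x\equiv1$ and $B=200$. By Lemma~\ref{lem:overlap}, we can find an independent set $I'$ of $G_1\cup G_2$ of weight $\Omega(w(I))$.

Consider an edge $e$ with $I_e\neq\emptyset$. If $s_e=0$, then $I_e=\{i_e\}$, and the capacity is respected. Otherwise, $I'$ has at most one task in $H_e$, and its demand is at most $d_{i_e}$. By \eqref{eq:bins} with $t=s_e/8$ and by \eqref{eq:quasi}, the tasks of $I'_e\setminus H_e$ have total demand at most $s_e/2+(48s_e+s_e/4)/100\leq s_e$. Hence $I'$ is feasible.
\end{proof}

\subsection{Linear programming}\label{sec:lp}
An edge $e$ is \emph{critical} for task $i$ if $e\in P_i$ and $u_e<2d_i$. For a path $Q$ of $T$ and an edge $e\in Q$, let
\[
F(e,Q)=\{k\in N_e:\ Q\text{ contains an edge that is critical for }k\}.
\]
The relaxation rests on the following observation. Suppose that $i$ and $k$ are chosen together and both use $e$. Then $i$ leaves room $d_k$ on $e$, and up to a constant factor this room suffices for all the traffic that passes through both $e$ and a critical edge of $k$. Hence $i$ need not be declared in conflict with that traffic.

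We use the variable $x_i$ for choosing $i$, the variable $y_{ik}$ for choosing both $i$ and $k$, and the variable $z_{iQ}$ for a conflict between $i$ and a path $Q$ of $T$.
\begin{subequations}\label{lp}
\begin{align}
\max\ wx\quad\text{s.t.}\quad 0\leq x\leq1,\quad y,z&\geq0,\nonumber\\
\sum_{i\in N_e}d_ix_i&\leq u_e&&\forall e\in E,\label{lp:cap}\\
\sum_{k\in N_e\setminus\{i\}}d_ky_{ik}&\leq(u_e-d_i)x_i&&\forall i\in N,\ e\in P_i,\label{lp:pair}\\
z_{iQ}+\sum_{k\in F(e,Q)\setminus\{i\}}y_{ik}&\geq x_i&&\forall i,\ Q,\ e\in Q\text{ critical for }i,\label{lp:cover}\\
\sum_{i:\,v\in P_i}z_{iQ}&\leq2&&\forall Q,\ v\in V.\label{lp:two}
\end{align}
\end{subequations}
Since $T$ has fewer than $|V|^2$ paths, the program has polynomial size. The inequalities~\eqref{lp:pair} are the usual products of Sherali and Adams~\cite{SA}.

\begin{lem}\label{lem:relax}
The optimum of \eqref{lp} is at least $\OPT$.
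\end{lem}
\begin{proof}
Let $x$ be the characteristic vector of a feasible set $I$, and let $y_{ik}=x_ix_k$. Put $z_{iQ}=1$ if some edge $e\in Q$ is critical for $i$ and satisfies $F(e,Q)\cap I=\{i\}$, and call such an edge a witness for $i$. Put $z_{iQ}=0$ otherwise. Only \eqref{lp:two} requires an argument.

Suppose that three tasks with $z_{iQ}=1$ contain $v$. They meet $Q$, so they all contain the vertex $v'$ of $Q$ nearest to $v$. Two of them, say $i$ and $k$, have witnesses $e$ and $e'$ on the same side of $v'$ in $Q$, where $e$ is not farther from $v'$ than $e'$. Then $P_k$ contains $e$, so $k\in F(e,Q)\cap I$. This contradicts the choice of $e$.
\end{proof}

From now on, fix an optimal solution $(x,y,z)$ of \eqref{lp}, and put $W=wx$ and $N^+=\{i:x_i>0\}$.

\begin{defn}
A task $i\in N^+$ \textbf{blocks} a path $Q$ at the edge $e\in Q$ if $e$ is critical for $i$ and $\sum_{k\in F(e,Q)\setminus\{i\}}y_{ik}<x_i/2$. A \textbf{blocker} of a task $j$ is a task $i\neq j$ that blocks $P_j$ at some edge.
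\end{defn}

\begin{lem}\label{lem:block}
The following statements hold.
\begin{enumerate}[(i)]
\item For every path $Q$ and vertex $v$, the tasks that block $Q$ and contain $v$ have total $x$-value at most $4$.
\item If $i$ blocks $Q$ at $e$, then it blocks every subpath of $Q$ containing $e$.
\item Let $I\subseteq N^+$ satisfy $d(I_e)\leq6u_e$ for all $e\in E$. If no task of $I$ has a blocker in $I$, then $I$ satisfies~\eqref{eq:quasi}.
\end{enumerate}
\end{lem}
\begin{proof}
If $i$ blocks $Q$, then $z_{iQ}>x_i/2$ by \eqref{lp:cover}, so (i) follows from \eqref{lp:two}. Statement (ii) holds because shortening $Q$ can only shrink $F(e,Q)$.

For (iii), let $i\in I_e$. If $e$ is not critical for $i$, then $d(I_e)\leq6u_e\leq12(u_e-d_i)$. Assume that $e$ is critical for $i$, and fix $k\in N_e$. Starting with $e$, walk along $P_k$ in each of the two directions and record the first edge that is critical for $k$, if there is one. Every $j\in I_e$ with $k\in F(e,P_j)$ uses a recorded edge. These edges have capacity less than $2d_k$, so such tasks $j$ have total demand at most $24d_k$. Since $i$ blocks no path $P_j$ with $j\in I_e\setminus\{i\}$, we get
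\[
\frac{x_i}{2}\,d(I_e\setminus\{i\})\leq\sum_{j\in I_e\setminus\{i\}}d_j\sum_{k\in F(e,P_j)\setminus\{i\}}y_{ik}\leq24\sum_{k\in N_e\setminus\{i\}}d_ky_{ik}\leq24(u_e-d_i)x_i,
\]
where the last step is \eqref{lp:pair}. Dividing by $x_i/2$ gives \eqref{eq:quasi}.
\end{proof}

\subsection{Classes of small overlap}\label{sec:classes}
Lemma~\ref{lem:block} bounds the blockers of a task at each vertex, but a task may have blockers all along its path. The following lemma, the main step of the analysis, deals with this.

\begin{lem}\label{lem:classes}
One can find in polynomial time a set $A\subseteq N^+$ with $\sum_{i\in A}w_ix_i\geq W/2$ and a partition of $A$ into at most $2\log D+9$ classes such that
\begin{equation}\label{eq:classes}
\sum_{i\in\mathcal B(j)}x_i\min\{w_i,w_j\}\leq40w_j\qquad\text{for all }j\in A,
\end{equation}
where $\mathcal B(j)$ is the set of blockers of $j$ that belong to the class of $j$.
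\end{lem}

To define the classes, we measure parts of the tree by the LP value located in them. Place a mass of $w_ix_i$ on one endpoint of $P_i$ for every task $i$, and let $\mu_v$ be the total mass at $v$. Thus $\mu(V)=W$. The \emph{span} $\sigma_i$ of task $i$ is $W$ minus the total mass of the two heaviest components of $T-V(P_i)$. If there are fewer than two components, all of them are subtracted. For every $C\subseteq V$,
\begin{equation}\label{eq:span}
\text{if $V(P_i)\subseteq C$ and $T-C$ has at most two components, then $\sigma_i\leq\mu(C)$,}
\end{equation}
because each component of $T-C$ lies in a component of $T-V(P_i)$.

\begin{cl}\label{cl:inner}
The blockers of any task $j$ can be divided into \emph{outer} and \emph{inner} ones such that the outer ones have total $x$-value at most $8$, every inner one satisfies $\sigma_i\leq\sigma_j$, and
\[
\sum_{i\text{ inner}}x_i\sigma_i\leq4\sigma_j,\qquad\sum_{i\text{ inner}}x_iw_i\leq\sigma_j.
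\]
\end{cl}
\begin{proof}
Let $Y$ be the set of the at most two vertices of $P_j$ to which the components subtracted in the definition of $\sigma_j$ are attached. A blocker is outer if its path meets $Y$, and inner otherwise. Lemma~\ref{lem:block}(i) gives the bound on the outer blockers.

For a vertex $v$ of $P_j$, let $T_v$ be the set of vertices whose nearest vertex on $P_j$ is $v$. Then $\sum_{v\in V(P_j)\setminus Y}\mu(T_v)\leq\sigma_j$. For an inner blocker $i$, let $C_i$ be the union of the sets $T_v$ over the vertices $v$ of the subpath $P_i\cap P_j$. The set $C_i$ contains $V(P_i)$, and $T-C_i$ has at most two components. By \eqref{eq:span}, $\sigma_i\leq\mu(C_i)\leq\sigma_j$. Lemma~\ref{lem:block}(i) gives
\[
\sum_{i\text{ inner}}x_i\mu(C_i)\leq4\sum_{v\in V(P_j)\setminus Y}\mu(T_v)\leq4\sigma_j.
\]
Finally, the mass $w_ix_i$ of an inner blocker was placed in some $T_v$ with $v\notin Y$, which proves the last inequality of the claim.
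\end{proof}

We also need standard separators of a tree. A \emph{link} of a set $X\subseteq V$ is a path that has both ends in $X$ and no inner vertex in $X$.

\begin{cl}\label{cl:sep}
For every $M>0$, one can find a set $X\subseteq V$ with $|X|\leq2W/M$ that has at most $|X|$ links, such that every component of $T-X$ has mass at most $M$ and at most two neighbors in $X$.
\end{cl}
\begin{proof}
Root the tree. As long as possible, select a deepest vertex whose remaining subtree has mass greater than $M$, and remove this subtree. At most $W/M$ vertices are selected, and the components left by deleting them from $T$ have mass at most $M$. Let $X$ be their closure under lowest common ancestors; this at most doubles their number. A component of $T-X$ has at most one neighbor above it. It has at most one below it, since the lowest common ancestor of two such neighbors would lie in the component. Every link joins a vertex of $X$ to its nearest proper ancestor in $X$, which bounds the number of links.
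\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:classes}]
Put $\Lambda=32D$. For $i\in N^+$, consider the interval of integers
\[
J_i=\{m\in\{1,\dots,D\}:\ w_i\leq2^m\text{ and }\Lambda2^m<\sigma_i\}.
\]
Call $i$ \emph{short} if $J_i=\emptyset$, and \emph{long} otherwise. Short and long tasks are put into different classes.

If $i$ is short, then \eqref{eq:range} and the choice $m=\lceil\log w_i\rceil$ show that $\sigma_i<2\Lambda w_i$. Its class is indexed by the least integer $r\geq0$ with $\sigma_i\leq2^rw_i$. This gives at most $\log D+8$ classes.

If $i$ is long, let $m_i$ be the element of $J_i$ divisible by the highest power of two. Its class is indexed by this power of two. This gives at most $\log D+1$ further classes.

For $m=1,\dots,D$, let $X_m$ be the set given by Claim~\ref{cl:sep} for $M=\Lambda2^m$. The path of a long task $i$ meets $X_{m_i}$. Indeed, otherwise it would lie in a component of $T-X_{m_i}$, and \eqref{eq:span} would give $\sigma_i\leq\Lambda2^{m_i}$.

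Discard every long task $i$ that blocks a link of $X_{m_i}$, and let $A$ consist of the remaining tasks of $N^+$. A discarded task contains an end of the link it blocks. This is clear if the link is a single edge. Otherwise, the inner vertices of the link lie in a component of $T-X_{m_i}$ whose only neighbors are the two ends, and $P_i$ meets both this component and $X_{m_i}$. By Lemma~\ref{lem:block}(i), a link of $X_m$ therefore accounts for discarded tasks of total $x$-value at most $8$, each of weight at most $2^m$. The discarded LP value is at most
\[
\sum_{m=1}^D|X_m|\cdot8\cdot2^m\leq\frac{16DW}{\Lambda}=\frac W2.
\]
It remains to prove \eqref{eq:classes}. The outer blockers of $j$ contribute at most $8w_j$, so it suffices to bound the contribution of the inner blockers in $\mathcal B(j)$ by $32w_j$.

\medskip\noindent\emph{Case 1: $j$ is short.}
Let $r$ be the index of its class. If $r=0$, then Claim~\ref{cl:inner} bounds the contribution by $\sigma_j\leq w_j$. If $r\geq1$, then $w_i<2^{1-r}\sigma_i$ for all $i\in\mathcal B(j)$, and Claim~\ref{cl:inner} gives the bound $2^{1-r}\cdot4\sigma_j\leq8w_j$.

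\medskip\noindent\emph{Case 2: $j$ is long.}
We first show that, for every $m$,
\begin{equation}\label{eq:perscale}
x(\{i\in\mathcal B(j):m_i=m\})\leq16.
\end{equation}
Let such a task $i$ block $P_j$ at $e$. The edge $e$ cannot lie between two vertices of $X_m$ on $P_j$, since then $i$ would block a link by Lemma~\ref{lem:block}(ii) and would have been discarded. Hence $e$ has an end in a component of $T-X_m$ that contains an endpoint of $P_j$. As $P_i$ meets $X_m$, it contains a neighbor of this component. There are at most two such components, with at most four neighbors in total. Now \eqref{eq:perscale} follows from Lemma~\ref{lem:block}(i).

In particular, the tasks with $m_i=m_j$ contribute at most $16w_j$. Let $i\in\mathcal B(j)$ satisfy $m_i\neq m_j$. The highest powers of two dividing $m_i$ and $m_j$ are equal, so some integer $m'$ strictly between them is divisible by a higher power of two. By the choice of $m_j$, we have $m'\notin J_j$.

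If $m_i>m_j$, then $m'\notin J_j$ means that $\sigma_j\leq\Lambda2^{m'}$. Since $\Lambda2^{m'}<\Lambda2^{m_i}<\sigma_i$, the blocker $i$ is outer.

If $m_i<m_j$, then $m'\notin J_j$ means that $w_j>2^{m'}\geq2\cdot2^{m_i}$. By \eqref{eq:perscale} and $w_i\leq2^{m_i}$, all tasks of this kind together contribute at most $\sum_{m:\,2^m<w_j/2}16\cdot2^m\leq16w_j$. This proves \eqref{eq:classes}.
\end{proof}

\subsection{An $O(\log\log n)$-approximation algorithm}\label{sec:alg}

\begin{algorithm}[h]
\caption{\quad\textsc{TreeFlow}}\label{alg:main}
\begin{algorithmic}
\State Delete the tasks lighter than $w_{\max}/n$, and scale the weights so that \eqref{eq:range} holds.
\State Compute an optimal solution $(x,y,z)$ of \eqref{lp}.
\State Compute $A$ and its classes by Lemma~\ref{lem:classes}.
\State Let $G_{\mathrm{block}}$ be the graph on $A$ joining each $j$ to the members of $\mathcal B(j)$.
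\State Let $G_{\mathrm{bin}}$ be the graph of Lemma~\ref{lem:bins} for $A$, $x$ and $B=1$.
\State Compute an independent set $I$ of $G_{\mathrm{block}}\cup G_{\mathrm{bin}}$ by Lemma~\ref{lem:overlap}.
\State Let $I^*$ be the heaviest intersection of $I$ with a class.
\State \textbf{output} the subset of $I^*$ given by Lemma~\ref{lem:repair}
\end{algorithmic}
\end{algorithm}

\begin{thm}\label{thm:main}
Algorithm~\ref{alg:main} is a deterministic polynomial-time $O(\log\log4\rho)$-approximation algorithm for UFT, where $\rho=\min\{n,w_{\max}/w_{\min}\}$.
\end{thm}
\begin{proof}
Let $W_A=\sum_{i\in A}w_ix_i\geq W/2$. Multiplying \eqref{eq:classes} by $x_j$ and summing over $j\in A$ gives $\Phi(G_{\mathrm{block}})\leq40W_A$. The graph $G_{\mathrm{bin}}$ has a $4$-flat order, so $\Phi(G_{\mathrm{bin}})\leq4W_A$. Lemma~\ref{lem:overlap} with $\theta=44$ yields $w(I)\geq W_A/178$, and hence
\[
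w(I^*)\geq\frac{W}{356\,(2\log D+9)}.
\]
By \eqref{eq:bins} with $t=u_e$ and by \eqref{lp:cap}, we have $d(I^*_e)\leq6u_e$ for every edge $e$. The set $I^*$ lies in one class and is independent in $G_{\mathrm{block}}$, so none of its tasks has a blocker in $I^*$. By Lemma~\ref{lem:block}(iii), $I^*$ satisfies \eqref{eq:quasi}. Lemma~\ref{lem:repair} therefore returns a feasible set of weight $\Omega(W/(1+\log D))$.

By Lemma~\ref{lem:relax}, $W$ is at least half of the optimum of the original instance, taken with the scaled weights. Finally, $1+\log D=O(\log\log4\rho)$, and every step takes polynomial time.
\end{proof}

\section{Unweighted unsplittable flow on trees}\label{sec:unweighted}
For unit weights, we have $\rho=D=1$. The first step of the algorithm deletes nothing, and there are at most nine classes.

\begin{cor}\label{cor:unw}
For unit weights, UFT has a deterministic polynomial-time constant-factor approximation algorithm, and the integrality gap of \eqref{lp} is bounded by a constant.
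\end{cor}

Since the problem is APX-hard~\cite{GVY}, this is best possible up to the value of the constant, unless P${}={}$NP. Theorem~\ref{thm:main} also gives a constant factor whenever $w_{\max}/w_{\min}$ is bounded.

\section{Bag constraints}\label{sec:bags}
A bag is a clique of total $x$-value at most one, so it is compatible with any order. On the other hand, once bags are available, the branching of the tree in Section~\ref{sec:complexity} can be encoded in the capacities.

\begin{thm}\label{thm:bag}
UFT with bag constraints has a deterministic polynomial-time $O(\log\log4\rho)$-approximation algorithm. It is NP-hard to approximate within any constant factor, even if $T$ is a path.
\end{thm}
\begin{proof}
Add the inequality $x(U)\leq1$ to \eqref{lp} for every bag $U$. The proof of Lemma~\ref{lem:relax} is unchanged. In Algorithm~\ref{alg:main}, also join any two tasks of $A$ from the same bag. Every order is $1$-flat for the graph of these additional edges, so the proof of Theorem~\ref{thm:main} goes through with $\theta=45$.

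For the hardness, take an instance of the last-edge problem. List its vertices in post-order as $b_1,\dots,b_{p+1}$, so that $b_{p+1}$ is the root, and put $c(b_r)=8^{p+1-r}$. Form a path whose edges correspond to $b_1,\dots,b_p$ in this order, where the edge of $b$ has capacity $c(b)$. A task running from a vertex $t$ down to a vertex $b$ is replaced by a task that uses the edges of $b$ and of its descendants. These edges are consecutive. The demand of the task is $c(b)-2c(t)$, which lies between $\frac34c(b)$ and $c(b)$. Weights and bags are kept. The edge of $b$ is then used exactly by the tasks that originally ended at $b$ or at an ancestor of $b$.

Suppose that a task from $t$ to $b$ contains the last edge of another task, which ends at $b'$. Then $b'$ lies strictly below $t$, and both tasks use the edge of $b$. The second task has demand at least $\frac34c(b')\geq6c(t)$, while the first leaves room $2c(t)$. Hence every feasible set is admissible.

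Conversely, the tasks of an admissible set end at distinct vertices. Consider the edge of $b$. If a chosen task runs from $t$ to $b$, then the other chosen tasks using this edge end at $t$ or above, and their total demand is at most $\frac87c(t)\leq2c(t)$. If no chosen task ends at $b$, then the load is at most $c(b)/7$. Hence every admissible set is feasible, and Lemma~\ref{lem:lastedge} applies.
\end{proof}

\section{Conclusion}
Unless P${}={}$NP, the weights decide whether unsplittable flow on trees can be approximated within a constant factor. This is possible for unit weights and impossible for arbitrary weights, for which rounding along flat orders gives the ratio $O(\log\log n)$. The same holds with bag constraints, on trees as well as on paths.

The exact order of growth of the best ratio in the weighted case remains open. Our constant for unit weights is very large, and it would be interesting to find an algorithm with a small one.

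\end{document}
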